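\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,bm}
\numberwithin{equation}{section}
\newtheorem{df}{Definition}[section]
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}
\newtheorem{lm}[df]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Uniqueness Classes for the Cubic Schr\"odinger Equation\\ and for an Infinite Vortex Filament}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace*{-1.5cm}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation on the line for solutions which need not decay. In the defocusing case, we prove that the initial datum determines the solution with no condition at infinity. In the focusing case, we prove that uniqueness holds if the mass in $[-R,R]$ is $O(R^3)$, and that it fails for smooth solutions with mass $O(R^{3+\varepsilon})$. The same threshold holds for the bending energy of a vortex filament.
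\end{abstract}

\section{Introduction and Problem Setting}

The curvature and torsion of a thin vortex in an ideal fluid evolve, to leading order, by the cubic nonlinear Schr\"odinger equation. Basic vortices such as lines and helices are infinitely long, so it is natural to allow solutions which do not decay. This paper asks how fast a solution of
\begin{equation}\label{nls}
\left\{\begin{array}{ll}
iq_t+q_{ss}+2\sigma|q|^2q=0, & s\in\R,\ 0<t<T,\\[2mm]
q(s,0)=q_0(s), & s\in\R,
\end{array}\right.
\end{equation}
may grow at infinity before uniqueness is lost. Here $q$ is complex valued, $\sigma=1$ is the focusing case, and $\sigma=-1$ is the defocusing case. We ask the same question for the Localized Induction Equation (LIE)
\begin{equation}\label{lie}
\bm x_t=\bm x_s\times\bm x_{ss},\qquad |\bm x_s|=1,
\end{equation}
where $\bm x(s,t)\in\R^3$ is the position of the filament. We take either $s\in\R$, or $s\ge0$ together with the wall condition
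\begin{equation}\label{wall}
\bm x_s(0,t)=\bm a
\end{equation}
for a fixed unit vector $\bm a$. The transformation of Hasimoto \cite{Ha}, in the form given by Koiso \cite{Ko}, relates (\ref{lie}) to (\ref{nls}) with $\sigma=1$.

For linear equations the question is classical. Tychonoff \cite{Ty} and T\"acklind \cite{Ta} found that the threshold for the heat equation is essentially Gaussian growth, and the same is true for the free Schr\"odinger equation \cite{GS}. Brezis \cite{Br} showed that superlinear absorption can remove the need for any condition at infinity in elliptic and parabolic equations. Much less is known for nonlinear dispersive equations. For the KdV equation, Chapouto, Killip, and Visan \cite{CKV} proved that bounded solutions are unique, and Cohen and Kappeler \cite{CK} gave examples of non-uniqueness in certain subregions of the half plane $t>0$. For (\ref{nls}), uniqueness in $C([0,T];H^{1/6})$ is due to Guo, Kwon, and Oh \cite{GKO} on the circle and to Kwon, Oh, and Yoon \cite{KOY} on the line. Bourgain \cite{Bo} compared solutions with logarithmic growth and some regularity, and Dodson, Soffer, and Spencer \cite{DSS} studied bounded data. For closed filaments there is the weak--strong uniqueness theorem of Jerrard and Smets \cite{JS}. To our knowledge, it was not known whether two merely bounded solutions of (\ref{nls}) with the same datum must coincide, nor whether any condition at infinity is needed. We answer both questions and find the optimal power of growth.

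We take the wall condition from Aiki \cite{A}, who solved (\ref{lie}) for a filament standing on a slanted plane (see also \cite{AI}). He differentiates (\ref{wall}) repeatedly in $t$ and uses the equation to trade $t$-derivatives for $s$-derivatives. This gives an infinite family of identities at the wall, such as $\bm x_s\times\partial_s^{2j+1}\bm x=\bm 0$, which he applies one order at a time to remove boundary terms from energy estimates. We regard an arbitrary point as a wall, where the Lax pair gives similar identities of all orders at once. They combine into a single Riccati equation in $t$ for a generating series. In the focusing case we sum this series and obtain a solution on the whole line from its values at the wall. In the defocusing case the series is the expansion of a bounded holomorphic function. This function must then obey the Riccati equation itself, which prevents anything from entering from infinity.

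Several of our tools are known. The Lax pair is that of Zakharov and Shabat \cite{ZS}. The holomorphic function just mentioned is the Weyl function, whose evolution was derived by Sakhnovich and his coauthors \cite{Sa2,FKRS} under boundedness assumptions on the solution. The Borel transform of the series is an analogue of the $A$-amplitude of Simon \cite{Si}, and we recover $q$ from it by an equation of Krein type, as in the inverse theory of \cite{Sa1}. Comparing two fundamental matrices by the Phragm\'en--Lindel\"of principle is a standard device in inverse spectral theory \cite{Be}. Solving sideways from Gevrey data goes back to \cite{Ty}; see \cite{MRR} for the linear Schr\"odinger equation and \cite{LRR} for nonlinear equations on a bounded interval. We prove everything that we need from these theories.

The paper is arranged as follows. Section 2 fixes the notation and states the results. Section 3 derives the identities at a wall and estimates their generating series. Section 4 constructs the solutions which violate uniqueness. Section 5 proves the uniqueness theorems, and Section 6 treats the filament.

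\section{Function Spaces, Notations, and Main Theorems}

Spaces such as $L^2_{\loc}$ and $H^{\pm1}_{\loc}$ refer to the variable $s\in\R$, and $\langle\cdot,\phi\rangle$ is the pairing with a test function $\phi$. For a matrix, $|\cdot|$ is the Frobenius norm. The letter $C$ stands for a constant which may change between occurrences.

Recall that $L^1_{\loc}\subset H^{-1}_{\loc}$, that $H^1_{\loc}$ is an algebra, and that $H^{-1}_{\loc}$ is a module over it. We set
\[
\mathcal X=\{f\in L^\infty(0,T;H^1_{\loc})\ ;\ f_t\in L^\infty(0,T;H^{-1}_{\loc})\}.
\]
Elements of $\mathcal X$ are continuous on $\R\times[0,T]$. Mollification in $t$ shows that smooth functions of elements of $\mathcal X$ belong to $\mathcal X$, and that the usual product and chain rules hold for $\partial_t$.

\begin{df}\label{sol}
A solution of {\rm(\ref{nls})} is a function
\[
q\in L^\infty(0,T;L^2_{\loc})\cap L^3_{\loc}(\R\times[0,T])
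\]
which satisfies the equation in the sense of distributions.
\end{df}
By the equation, such a function is weakly continuous from $[0,T]$ to $L^2_{\loc}$ after a change on a null set of times. We always use this representative, which gives a meaning to the initial condition.

\begin{Th}\label{T1}
Let $\sigma=-1$. Two solutions of {\rm(\ref{nls})} with the same initial datum coincide.
\end{Th}

\begin{Th}\label{T2}
Let $\sigma=1$.

{\rm(i)} Two solutions of {\rm(\ref{nls})} with the same initial datum coincide if each satisfies, for some $K$,
\begin{equation}\label{growth}
\sup_t\int_{-R}^R|q(s,t)|^2\,ds\le KR^3\qquad(R\ge1).
\end{equation}

{\rm(ii)} For every $\varepsilon>0$, the equation has a solution $q\in C^\infty(\R^2)$ which is even in $s$, vanishes for $t\notin(0,1)$, is not identically zero, and satisfies {\rm(\ref{growth})} with $R^{3+\varepsilon}$ in place of $R^3$.
\end{Th}

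\begin{Th}\label{T3}
Consider {\rm(\ref{lie})} either on the line, or on the half line with {\rm(\ref{wall})}.

{\rm(i)} Two smooth solutions on $[0,T]$ with the same initial curve coincide if each satisfies $\sup_t\int_{|s|\le R}|\bm x_{ss}|^2\,ds=O(R^3)$ as $R\to\infty$.

{\rm(ii)} For every $\varepsilon>0$, there is a smooth solution for $t\in\R$ which equals $s\bm a$ for $t\le0$, is not straight at some later time, and satisfies $\sup_t\int_{|s|\le R}|\bm x_{ss}|^2\,ds=O(R^{3+\varepsilon})$.
\end{Th}

Condition (\ref{growth}) holds if $|q|\le C(1+|s|)$. In particular, bounded solutions are unique for both signs. It also holds for periodic solutions and for solutions in $L^\infty(0,T;L^2(\R))$. There we obtain uniqueness as soon as $|q|^2q$ is locally integrable. We do not decide intermediate rates such as $R^3\log R$, and we make no claim about existence for general data.

\section{Identities at a wall and their generating series}

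\subsection{The Riccati equations}
For a function $q$ and a complex parameter $\lambda$, set
\[
J=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad
Q=\begin{pmatrix}0&\sigma\bar q\\-q&0\end{pmatrix},
\]
\[
U=\frac\lambda2J+Q,\qquad V=i\lambda U+i\sigma|q|^2J+iJQ_s .
\]
For a $2\times2$ matrix $W$, we write $W[m]=W_{21}+(W_{22}-W_{11})m-W_{12}m^2$. This is the derivative of $m=w_2/w_1$ when the derivative of the vector $w$ is $Ww$. Explicitly,
\begin{align*}
U[m]&=\lambda m-q-\sigma\bar qm^2,\\
V[m]&=i\big(\lambda U[m]+2\sigma|q|^2m-q_s+\sigma\bar q_sm^2\big).
\end{align*}

\begin{lm}\label{zc}
Let $q$ be smooth in $s$ and absolutely continuous in $t$, along with its $s$-derivatives. Set $r=q_t-i(q_{ss}+2\sigma|q|^2q)$. Then
\begin{equation}\label{curv}
U_t-V_s+[U,V]=S:=\begin{pmatrix}0&\sigma\bar r\\-r&0\end{pmatrix}.
\end{equation}
If $m_s=U[m]$, then $\mathcal E=m_t-V[m]$ satisfies
\begin{equation}\label{res}
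\mathcal E_s=(\lambda-2\sigma\bar qm)\mathcal E+S[m].
\end{equation}
\end{lm}
\pf Since $JQ=-QJ$ and $Q^2=-\sigma|q|^2I$, the left-hand side of (\ref{curv}) is $Q_t-iJQ_{ss}+2iJQ^3=S$. Differentiating $\mathcal E$ gives
\[
\mathcal E_s=(\partial_mU[m])\,\mathcal E+(U_t-V_s)[m]+(\partial_mU[m])V[m]-(\partial_mV[m])U[m],
\]
and the last two terms together equal $[U,V][m]$. \qed

For the rest of this section and in Section 4, we take $\sigma=1$. Given $q$, the equation $m_s=U[m]$ has exactly one formal solution $m=\sum_{n\ge0}m_n\lambda^{-n-1}$, namely
\begin{equation}\label{mn}
m_0=q,\qquad m_{n+1}=\partial_sm_n+\bar q\sum_{j+l=n-1}m_jm_l .
\end{equation}
Thus $m_n-\partial_s^nq$ is a polynomial in derivatives of $q$ and $\bar q$ of order less than $n$. Hence the values $m_n(0)$, $n\geq0$, determine the Taylor series of $q$ at $s=0$.

In terms of $q$, the wall condition (\ref{wall}) is $q_s(0,t)=0$; see Section 6. Let $h\in C^\infty(\R)$ be the value of $q$ at the wall. The relation $q_{ss}=-iq_t-2|q|^2q$ determines a unique formal power series $\hat q$ in $s$, with coefficients smooth in $t$, which solves the equation and satisfies $\hat q(0,t)=h(t)$ and $\hat q_s(0,t)=0$. By uniqueness, $\hat q$ is even in $s$. This evenness is the counterpart of the identities in \cite{A}. The next lemma describes the whole series.

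\begin{lm}\label{wallid}
Let $a_n(t)=m_n(0,t)$, where $m_n$ is computed from $\hat q$. Then $a_0=h$, $a_1=0$, and
\begin{equation}\label{an}
a_{n+2}=-i\partial_ta_n-2|h|^2a_n+\bar h\sum_{j+l=n}a_ja_l\qquad(n\ge0).
\end{equation}
\end{lm}
\pf The identity (\ref{res}) holds for formal series, with $S=0$. The series $\mathcal E$ contains no positive power of $\lambda$. If it had a nonzero leading term, the right-hand side of (\ref{res}) would have higher degree in $\lambda$ than the left-hand side. Hence $m_t=V[m]$. At $s=0$, the coefficient of $\lambda^{-n-1}$ in this equation is (\ref{an}). \qed

\subsection{Estimate of the coefficients}
Fix $1<\theta<2$, and for $\rho>0$ define the Gevrey norm
\[
\|h\|_\rho=\sum_{j\ge0}\frac{\rho^j}{(j!)^\theta}\sup_t|h^{(j)}(t)|.
\]
By the Leibniz rule, this norm is submultiplicative. We use the convention $0^0=1$.

\begin{lm}\label{gev}
If $M=\|h\|_\rho<\infty$, there is $C_1\ge1$ such that
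\begin{equation}\label{anb}
\|a_n\|_{\rho/e}\le M(C_1n^{\theta/2})^n\qquad(n\ge0).
\end{equation}
\end{lm}
\pf Fix $N\ge1$. For $n\le N$, set $\rho_n=\rho e^{-n/N}$ and $b_n=\|a_n\|_{\rho_n}$. For $n+2\le N$, we have
\[
\|\partial_ta_n\|_{\rho_{n+2}}\le\rho_n^{-1}\sup_{j\geq0}\big((j+1)^\theta e^{-2j/N}\big)\,b_n\le C_0N^\theta b_n,
\]
with $C_0\geq1$ independent of $n$ and $N$. By (\ref{an}),
\[
b_{n+2}\le(C_0N^\theta+2M^2)b_n+M\sum_{j+l=n}b_jb_l .
\]
Since $n+1\le N^\theta$, induction gives $b_n\le M(C_1N^{\theta/2})^n$ for $n\le N$, where $C_1^2=C_0+3M^2$. Now take $N=n$. \qed

\section{Construction of a solution from its values at the wall}

\begin{pr}\label{side}
Let $1<\theta<2$ and $\|h\|_\rho<\infty$. Then the focusing equation has a solution $q\in C^\infty(\R^2)$, even in $s$, such that $q(0,t)=h(t)$ and
\begin{equation}\label{mass}
\sup_t\int_{-R}^R|q(s,t)|^2\,ds\le CR^{(2+\theta)/(2-\theta)}\qquad(R\ge1).
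\end{equation}
If $h$ vanishes to infinite order at $t$, then $q(\cdot,t)=0$.
\end{pr}
For each $\theta>1$ there is a nonzero function supported in $[0,1]$ with $\|h\|_\rho<\infty$ for some $\rho$. The exponent in (\ref{mass}) tends to $3$ as $\theta\to1$. Hence Proposition \ref{side} implies Theorem \ref{T2} (ii). We prove it in two steps.

\subsection{Summation of the series}
Since $\theta<2$, Lemma \ref{gev} shows that
\[
A(y,t)=\sum_{n\ge0}a_n(t)\frac{y^n}{n!}
\]
is smooth in $t$ with values in the entire functions of $y$. We omit $t$ from the notation. For $s>0$, let $\mathcal A$ be the operator
\[
(\mathcal A\chi)(y)=\int_0^yA(y-\eta)\chi(\eta)\,d\eta
\]
on $L^2(0,s)$. Since $I+\mathcal A\mathcal A^*\ge I$, the system
\begin{equation}\label{krein}
f-\mathcal Ag=A,\qquad g+\mathcal A^*f=0
\end{equation}
has a unique solution $f(s,y)$, $g(s,y)$ for $0\le y\le s$, and the same is true for any other right-hand side. We define $q(s)=f(s,s)$.

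To see the regularity of $q$, rescale to $[0,1]$. Then $F(\eta)=f(s,s\eta)$ solves
\[
(I+K_sK_s^*)F=A(s\,\cdot),\qquad (K_s\chi)(\eta)=s\int_0^\eta A(s(\eta-\eta'))\chi(\eta')\,d\eta'.
\]
This equation makes sense for every real $s$. On each space $C^j[0,1]$, the operator $K_sK_s^*$ is compact and $I+K_sK_s^*$ is injective, hence invertible. The operators $K_s$ and $K_s^*$ extend to entire functions of $s$ which depend smoothly on $t$. Therefore $F$ is smooth in $(\eta,s,t)$. Moreover, $q=F(1)$ is defined and smooth on $\R^2$, and $q$ and $q_t$ are real analytic in $s$.

\begin{lm}\label{inv}
The coefficients {\rm(\ref{mn})} of this function $q$ satisfy $m_n(0)=a_n$. Furthermore, for every $s>0$ and $\chi\in L^2(0,s)$,
\begin{equation}\label{var}
\int_0^s|q|^2\le\|A-\mathcal A\chi\|^2_{L^2(0,s)}+\|\chi\|^2_{L^2(0,s)} .
\end{equation}
\end{lm}
\pf Differentiating (\ref{krein}) in $s$ gives
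\[
f_s-\mathcal Ag_s=0,\qquad g_s+\mathcal A^*f_s=-q(s)\overline{A(s-y)}.
\]
Replacing $y$ by $s-y$ in (\ref{krein}) and taking complex conjugates, we find that the pair $\big(\overline{g(s,s-y)},-\overline{f(s,s-y)}\big)$ solves the same system without the factor $q(s)$. Hence
\begin{equation}\label{fg}
f_s(s,y)=q(s)\overline{g(s,s-y)},\qquad g_s(s,y)=-q(s)\overline{f(s,s-y)}.
\end{equation}
Set
\begin{align*}
k_1(s,y)&=\int_0^s\overline{f(s,\eta)}A(y+\eta)\,d\eta,\\
k_2(s,y)&=A(s+y)+\int_0^sg(s,\eta)A(s+y-\eta)\,d\eta .
\end{align*}
These functions are smooth up to $s=0$. From (\ref{krein}), (\ref{fg}), and $g(s,s)=0$, we obtain
\[
\partial_sk_1=\bar qk_2,\qquad(\partial_s-\partial_y)k_2=-qk_1,\qquad k_2(s,0)=q(s).
\]
Consequently, the formal series
\[
w_1=1+\sum_{n\geq0}\partial_y^nk_1(s,0)\lambda^{-n-1},\qquad w_2=\sum_{n\geq0}\partial_y^nk_2(s,0)\lambda^{-n-1}
\]
satisfy $\partial_sw_1=\bar qw_2$ and $\partial_sw_2=\lambda w_2-qw_1$. So $w_2/w_1$ is the formal solution of $m_s=U[m]$. At $s=0$ we have $k_1=0$ and $k_2=A$, which gives $m_n(0)=a_n$.

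Next, (\ref{fg}) gives $\partial_sg(s,0)=-|q|^2$. With the inner product of $L^2(0,s)$, we thus have
\[
\int_0^s|q|^2=-g(s,0)=(f,A)=\|f\|^2+\|\mathcal A^*f\|^2 .
\]
Since $(f,A)=(f,A-\mathcal A\chi)+(\mathcal A^*f,\chi)$, the Cauchy--Schwarz inequality yields (\ref{var}). \qed

By Lemmas \ref{wallid} and \ref{inv}, the Taylor series of $q$ at $s=0$ is $\hat q$. The functions $iq_t+q_{ss}+2|q|^2q$ and $q(s,t)-q(-s,t)$ are therefore real analytic in $s\in\R$ with zero Taylor series, so they vanish. If $h$ vanishes to infinite order at $t$, then so does every $a_n$ by (\ref{an}). In that case $A(\cdot,t)=0$ and $q(\cdot,t)=0$. It remains to prove (\ref{mass}).

\subsection{Growth of the mass}
We apply (\ref{var}) with $s=R$. Let $n\ge1$ be an integer and $\Lambda=2eC_1n^{\theta/2}$. Let $\chi\in L^2(0,\infty)$ be the function with Laplace transform $1-\lambda^n(\lambda+\Lambda)^{-n}$. By Plancherel's theorem,
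\[
\|\chi\|^2\le\frac1{2\pi}\int_{\R}\min\Big(2,\frac{n\Lambda}{|\xi|}\Big)^2d\xi\le Cn\Lambda .
\]
On $[0,R]$ we have $A-\mathcal A\chi=\sum_ja_jB_j$, where $B_j$ has Laplace transform $\lambda^{n-j-1}(\lambda+\Lambda)^{-n}$.

For $j<n$, Plancherel's theorem gives $\|B_j\|_{L^2(0,\infty)}\le\Lambda^{-j-1/2}$, while $|a_j|\le M(\Lambda/2)^j$ by (\ref{anb}). These terms contribute at most $2M$ to the norm.

For $j=n+l$ with $l\geq0$, the function $B_j$ is the convolution of $y^l/l!$ with $y^{n-1}e^{-\Lambda y}/(n-1)!$. Hence $0\le B_j\le\Lambda^{-n}R^l/l!$ on $[0,R]$. The convexity of $x\log x$ gives $(n+l)^{n+l}\le2^{n+l}n^nl^l$, so that
\[
\sum_{l\ge0}|a_{n+l}|B_{n+l}\le Me^{-n}\sum_{l\ge0}\frac{(2C_1l^{\theta/2}R)^l}{l!}\le C\exp\big(-n+C_2R^{2/(2-\theta)}\big).
\]
Choose $n=\lceil(C_2+1)R^{2/(2-\theta)}\rceil$. Then $\|A-\mathcal A\chi\|_{L^2(0,R)}\le C$, and
\[
\int_0^R|q|^2\le C+Cn^{1+\theta/2}\le CR^{(2+\theta)/(2-\theta)}.
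\]
All constants are independent of $t$, and $q$ is even. This completes the proof of Proposition \ref{side}. \qed

\section{Uniqueness for problem (\ref{nls})}

In this section, solutions are understood as in Definition \ref{sol}. Then $U\in L^\infty(0,T;L^2_{\loc})$ and $V\in L^\infty(0,T;H^{-1}_{\loc})$. We write $q^\delta$ for the mollification of $q$ in $s$ by a compactly supported kernel, and use the superscript $\delta$ for the associated quantities. Lemma \ref{zc} applies to $q^\delta$, and since $q\in L^3_{\loc}$,
\begin{equation}\label{rd}
r^\delta=2i\sigma\big((|q|^2q)^\delta-|q^\delta|^2q^\delta\big)\to0\quad\text{in }L^1_{\loc}(\R\times[0,T]).
\end{equation}
For every $t$, we also have $U^\delta\to U$ in $L^2_{\loc}$ and $V^\delta\to V$ in $H^{-1}_{\loc}$, with bounds independent of $t$ and $\delta$.

\subsection{The linear system}

\begin{lm}\label{frame}
Let $q$ be a solution. There is a matrix function $\Phi(s,t,\lambda)$, entire in $\lambda$ and belonging to $\mathcal X$ for each $\lambda$, such that $\Phi_s=U\Phi$ for every $t$, and
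\[
\Phi_t=V\Phi,\qquad\Phi(0,0,\lambda)=I,\qquad\det\Phi=1.
\]
Moreover, $\Phi(s,t,-\bar\lambda)=\Sigma\overline{\Phi(s,t,\lambda)}\Sigma^{-1}$ with $\Sigma=\left(\begin{smallmatrix}0&-\sigma\\1&0\end{smallmatrix}\right)$.
\end{lm}
\pf Define $\Phi^\delta$ by solving $\Phi^\delta_t=V^\delta\Phi^\delta$ along $s=0$, starting from $I$, and then solving $\Phi^\delta_s=U^\delta\Phi^\delta$ for each $t$. It is entire in $\lambda$. It has determinant one and the stated symmetry, because $U^\delta$ and $V^\delta$ are traceless and have this symmetry. By (\ref{curv}), $Y^\delta=\Phi^\delta_t-V^\delta\Phi^\delta$ satisfies
\begin{equation}\label{Yd}
Y^\delta_s=U^\delta Y^\delta+S^\delta\Phi^\delta,\qquad Y^\delta(0,t)=0.
\end{equation}
Write $\Phi^\delta(s,t)=M^\delta(s,t)\Phi^\delta(0,t)$, and let $\lambda$ range over a bounded set. The matrices $M^\delta(\cdot,t)$ are uniformly bounded in $H^1_{\loc}$, and they converge in that space for each $t$. Choose a test function $\phi\ge0$ with $\int\phi=1$, supported so close to $0$ that $B^\delta=\int\phi M^\delta\,ds$ satisfies $|B^\delta-I|\le\frac12$. Then $Z^\delta=\int\phi\Phi^\delta\,ds=B^\delta\Phi^\delta(0,t)$ solves
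\[
\partial_tZ^\delta=\big(\langle V^\delta M^\delta,\phi\rangle+e^\delta\big)(B^\delta)^{-1}Z^\delta,
\]
where $e^\delta\to0$ in $L^1(0,T)$ by (\ref{rd}) and (\ref{Yd}). The coefficient converges in $L^1(0,T)$ by dominated convergence, and $Z^\delta(0)$ converges. So $Z^\delta$ converges uniformly in $t$.

It follows that $\Phi^\delta(\cdot,t)$ converges in $H^1_{\loc}$ for each $t$, with bounds uniform in $t$ and locally uniform in $\lambda$. Also $Y^\delta\to0$ in $L^1_{\loc}(\R\times[0,T])$. The limit $\Phi$ satisfies $\Phi(t)-\Phi(0)=\int_0^tV\Phi\,d\tau$ for every $t$, and it has all the other stated properties. \qed

Now let $q$ and $\tilde q$ be two solutions with the same initial datum. We mark the quantities belonging to $\tilde q$ with a tilde, and set
\[
p=|q|+|\tilde q|,\qquad G=\Phi\tilde\Phi^{-1}.
\]
Then $G$ is entire in $\lambda$, $\det G=1$, $|G(s,t,-\bar\lambda)|=|G(s,t,\lambda)|$, and
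\begin{equation}\label{G}
G_s=UG-G\tilde U,\qquad G_t=VG-G\tilde V,\qquad G(s,0,\lambda)=I.
\end{equation}
In particular,
\begin{equation}\label{Gs}
|G_s|\le(|\lambda|+Cp)|G|.
\end{equation}

\subsection{A criterion for uniqueness}
Let $\Gamma$ be the union of the eight rays $\arg\lambda\in\frac\pi8+\frac\pi4\mathbf Z$. On $\Gamma$ we have $|\re(i\lambda^2)|=|\lambda|^2/\sqrt2$.

\begin{pr}\label{crit}
Suppose that for some $t_1\in(0,T]$,
\begin{equation}\label{type}
\limsup_{\lambda\in\Gamma,\ |\lambda|\to\infty}|\lambda|^{-2}\log|G(0,t_1,\lambda)|\le\frac{t_1}{10}.
\end{equation}
Then $q=\tilde q$ for $0\le t\le t_1/2$.
\end{pr}
\pf Let $s_0$ be a Lebesgue point of the function $s\mapsto\int_0^Tp^2\,dt$. In this proof $|\lambda|$ is large, and constants may depend on $s_0$ but not on $\lambda$ or $t$. Set
\[
\ell=\frac1{4|\lambda|},\qquad I_\ell=[s_0-\ell,s_0+\ell],\qquad\beta(t)^2=\frac1{2\ell}\int_{I_\ell}p^2\,ds .
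\]
Then
\begin{equation}\label{beta}
\int_0^T\beta^2\,dt\le C,\qquad\beta^2\le C|\lambda|.
\end{equation}
Fix $\phi\in C_0^\infty(-1,1)$ with $\phi\ge0$ and $\int\phi=1$. For a function or distribution $W$, let $W_\ell$ be its pairing with $\ell^{-1}\phi((s-s_0)/\ell)$. Write $G=G^d+G^o$ for the diagonal and off-diagonal parts. By (\ref{G}),
\begin{equation}\label{do}
G^d_s=QG^o-G^o\tilde Q,\qquad G^o_s=\frac\lambda2[J,G^o]+QG^d-G^d\tilde Q .
\end{equation}
Note that $\frac12[J,\cdot]$ multiplies the $(2,1)$ entry by $1$ and the $(1,2)$ entry by $-1$. Estimating oscillations on $I_\ell$ by (\ref{Gs}) and (\ref{do}), we obtain, for each off-diagonal entry $P$ of $G$,
\begin{equation}\label{sup}
\sup_{I_\ell}|G|\le C|G_\ell|,\qquad\sup_{I_\ell}|P|\le2|P_\ell|+C\frac{\beta}{|\lambda|}|G_\ell| .
\end{equation}

The diagonal part of $V$ is $i(\frac12\lambda^2+\sigma|q|^2)J$, and the off-diagonal part is $V^o=i(\lambda Q+JQ_s)$. For a matrix function $W\in H^1(I_\ell)$, integration by parts gives
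\[
|(V^oW)_\ell|+|(W\tilde V^o)_\ell|\le C|\lambda|\beta\sup_{I_\ell}|W|+C(p|W_s|)_\ell .
\]
We use this with $W=G^o$ and with $W=G^d$. By (\ref{G}) and (\ref{beta})--(\ref{sup}),
\begin{equation}\label{ode}
\begin{aligned}
|\partial_tG^d_\ell|&\le C|\lambda|\beta|G^o_\ell|+C\beta^2|G_\ell|,\\
\Big|\partial_tG^o_\ell-\frac{i\lambda^2}2[J,G^o_\ell]\Big|&\le C|\lambda|\beta|G_\ell| .
\end{aligned}
\end{equation}
In particular $|G(s_0,t,\lambda)|\le Ce^{C|\lambda|^2}$, so $G(s_0,t,\cdot)$ has order at most two.

Now let $\lambda\in\Gamma$ and $\gamma=|\lambda|^2/\sqrt2$. In the linear part of (\ref{ode}), one off-diagonal entry grows at the rate $\gamma$ and the other decays at this rate. Let $P$ be the growing entry, and set $X=|P_\ell|^2$ and $Y=|G_\ell|^2-X$. We apply Young's inequality to (\ref{ode}), and absorb the square of the decaying entry by its damping term. Since $\beta^2=o(\gamma)$, we obtain
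\[
X'\ge\tfrac32\gamma X-C\beta^2Y,\qquad Y'\le\tfrac12\gamma X+C\beta^2Y .
\]
Hence
\[
(Y-X)'\le-\gamma X+2C\beta^2Y\le2C\beta^2(Y-X).
\]
As $X(0)=0$ and $Y(0)=2$, (\ref{beta}) gives $Y\le X+C$ on $[0,T]$. It follows that $X'\ge\gamma X-C|\lambda|$, and therefore
\[
X(t)\le\frac C{|\lambda|}+e^{-\gamma(t_1-t)}X(t_1)\qquad(0\le t\le t_1).
\]
By (\ref{type}) and (\ref{Gs}), $X(t_1)\le\exp\big((\frac{t_1}5+o(1))|\lambda|^2\big)$. Since $\frac15<\frac1{2\sqrt2}$, we conclude that $X(t)\to0$ along $\Gamma$ for $t\le t_1/2$.

For such $t$, (\ref{sup}) shows that $G(s_0,t,\cdot)$ is bounded on $\Gamma$ and that its growing entry tends to zero. Adjacent rays of $\Gamma$ make the angle $\pi/4$. By the Phragm\'en--Lindel\"of principle and Liouville's theorem, $G(s_0,t,\cdot)$ is constant. Each off-diagonal entry is the growing one on four of the rays, so $G^o(s_0,t,\cdot)=0$.

This holds for almost every $s_0$, and by continuity $G^o=0$ on $\R\times[0,t_1/2]$. Then (\ref{do}) gives $Q=G\tilde QG^{-1}$, and squaring gives $|q|=|\tilde q|$. The diagonal part of the time equation in (\ref{G}) now reads $G_t=0$. Thus $G=I$ and $Q=\tilde Q$. \qed

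By weak continuity, two solutions which agree on $[0,t_*)$ also agree at $t_*$, and we may restart from that time. To prove Theorem \ref{T1} and Theorem \ref{T2} (i), it is therefore enough to verify (\ref{type}) for some $t_1>0$.

\subsection{Proof of Theorem \ref{T2} (i)}
Suppose that both solutions satisfy (\ref{growth}). In this subsection, $C$ may depend on $K$ but not on $t_1$ or $\lambda$. Set $c=2\im\lambda$. Then
\[
V+cU=i\Big(\frac{|\lambda|^2}2+\sigma|q|^2\Big)J+i\bar\lambda Q+iJQ_s,
\]
and the first term is skew-Hermitian. So $|G|$ should change little along lines of velocity $c$.

Since $\det G=1$, the functions $u=\log|G|$ and $N=G/|G|$ belong to $\mathcal X$. By (\ref{G}),
\[
u_t+cu_s=\re\operatorname{tr}\Big(\big\{(i\bar\lambda Q+iJQ_s)N-N(i\bar\lambda\tilde Q+iJ\tilde Q_s)\big\}N^*\Big).
\]
By (\ref{Gs}), $|N_s|\le C(|\lambda|+p)$. Integrating by parts, we obtain for every test function $\psi\ge0$
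\begin{equation}\label{transport}
|\langle u_t+cu_s,\psi\rangle|\le C\int\big\{\psi(|\lambda|p+p^2)+|\psi_s|p\big\}\,ds .
\end{equation}
With $\phi$ as in the previous proof, take
\[
L=\frac{t_1|\lambda|}{20},\qquad\psi(s,t)=\frac1L\phi\Big(\frac{s-c(t-t_1)}L\Big)\qquad(0\le t\le t_1).
\]
The left-hand side of (\ref{transport}) is then $|\frac d{dt}\int\psi u\,ds|$. The support of $\psi$ lies in $|s|\le3t_1|\lambda|$. For large $|\lambda|$, (\ref{growth}) and the Cauchy--Schwarz inequality give
\[
\int\psi p^2\le Ct_1^2|\lambda|^2,\qquad\int\psi p\le Ct_1|\lambda|,\qquad\int|\psi_s|p\le C .
\]
Since $u(s,0)=\log\sqrt2$, it follows for $t_1\le1$ that
\[
\int\psi(s,t_1)u(s,t_1)\,ds\le C+Ct_1^2|\lambda|^2 .
\]
By (\ref{Gs}) and (\ref{growth}), the value $u(0,t_1)$ differs from this average by at most $L|\lambda|+CL^2$. Hence
\[
\log|G(0,t_1,\lambda)|\le C+\Big(\frac{t_1}{20}+Ct_1^2\Big)|\lambda|^2,
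\]
which gives (\ref{type}) for small $t_1$. \qed

\subsection{Proof of Theorem \ref{T1}}
Let $\sigma=-1$. We use the following consequence of the maximum principle. Suppose that $f$ is holomorphic in $\re\lambda>0$ and continuous up to the boundary, and that for some $B$, $B'$, and $a>0$,
\[
|f|\le B|1+\lambda|^2,\qquad|f|\le B'|1+\lambda|^2e^{-a\re\lambda}.
\]
Then $f(\lambda)e^{a\lambda}(1+\lambda)^{-2}$ is bounded in the half plane, and is at most $B$ in modulus on its boundary. Hence
\begin{equation}\label{mp}
|f|\le B|1+\lambda|^2e^{-a\re\lambda}.
\end{equation}
The constant $B'$ has disappeared. In our application, $B'$ carries all the dependence on the distant part of the solution.

\begin{lm}\label{weyl}
Let $q$ be a solution and $\re\lambda>0$. There is $m\in\mathcal X$ such that
\[
|m|\le1,\qquad m_s=U[m],\qquad m_t=V[m],
\]
and $m(\cdot,t)$ depends only on $q(\cdot,t)$ and $\lambda$. Moreover, $m(0,t)\to0$ as $\re\lambda\to\infty$.
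\end{lm}
\pf For $\re\lambda\ge0$, let $m^L$ solve $m_s=U[m]$ for $s\le L$ with $m^L(L,t)=0$. Every solution of this equation satisfies
\[
\partial_s(1-|m|^2)=-2|m|^2\re\lambda+2\re(q\bar m)(1-|m|^2).
\]
Hence $m^L$ exists for all $s\le L$ and $|m^L|<1$. It is holomorphic in $\lambda$ and continuous up to $\re\lambda=0$. For $L'>L$, the difference $d=m^{L'}-m^L$ solves $d_s=(\lambda+\bar q(m^{L'}+m^L))d$. So for $s<L$,
\[
|d(s)|\le2,\qquad|d(s)|\le\exp\Big(2\int_s^L|q|\Big)e^{-(L-s)\re\lambda}.
\]
By (\ref{mp}), $|d(s)|\le2|1+\lambda|^2e^{-(L-s)\re\lambda}$. For $\re\lambda>0$, the functions $m^L$ therefore converge, locally uniformly in $s$ and uniformly in $t$, to a solution $m$ of $m_s=U[m]$ with $|m|\le1$. The last assertion of the lemma follows from
\[
m(0,t)=e^{-\lambda}m(1,t)+\int_0^1e^{-\lambda y}(q-\bar qm^2)(y,t)\,dy .
\]

It remains to prove the equation in $t$. Fix $t\in[0,T]$ and $\psi\in C_0^\infty(-b,b)$, and define
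\[
\mathcal D(q,m)=\langle m(t)-m(0),\psi\rangle-\int_0^t\langle V[m],\psi\rangle\,d\tau .
\]
Let $L>b$, and let $m^{L,\delta}$ be the function $m^L$ for $q^\delta$. We integrate by parts in the terms containing $q^\delta_s$, and use $m_s=U^\delta[m]$ and $|m|\le1$. This gives
\begin{equation}\label{univ}
|\mathcal D(q^\delta,m^{L,\delta})|\le B|1+\lambda|^2\qquad(\re\lambda\ge0),
\end{equation}
where $B$ is independent of $L$ and $\delta\in(0,1)$.

On the other hand, we may solve (\ref{res}) for $\mathcal E=m^{L,\delta}_t-V^\delta[m^{L,\delta}]$ starting from $s=L$, where $\mathcal E=i(\lambda q^\delta+q^\delta_s)$. The result is
\[
\mathcal E(s)=E(s,L)\mathcal E(L)-\int_s^LE(s,y)S^\delta[m^{L,\delta}](y)\,dy,
\]
where
\[
E(s,y)=\exp\Big(-\int_s^y(\lambda+2\overline{q^\delta}m^{L,\delta})\Big).
\]
For $-b\le s\le y\le L$, we have $|E(s,y)|\le C_Le^{-(y-s)\re\lambda}$ with $C_L$ independent of $\delta$. The two terms of $\mathcal E$ give a decomposition $\mathcal D(q^\delta,m^{L,\delta})=f_1+f_2$ into holomorphic functions, continuous up to $\re\lambda=0$, with
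\[
|f_1|\le C_{L,\delta}|1+\lambda|e^{-(L-b)\re\lambda},\qquad|f_2|\le\epsilon_\delta .
\]
By (\ref{rd}), $\epsilon_\delta\to0$ as $\delta\to0$ for fixed $L$. By (\ref{univ}), $|f_1|\le(B+\epsilon_\delta)|1+\lambda|^2$. We apply (\ref{mp}) to $f_1$ and let $\delta\to0$ to obtain
\[
|\mathcal D(q,m^L)|\le B|1+\lambda|^2e^{-(L-b)\re\lambda}.
\]
Letting $L\to\infty$ gives $\mathcal D(q,m)=0$ for $\re\lambda>0$. Since $t$ and $\psi$ are arbitrary, $m\in\mathcal X$ and $m_t=V[m]$. \qed

Let $m$ and $\tilde m$ be given by Lemma \ref{weyl} for $q$ and $\tilde q$. They agree at $t=0$. Write $'$ for $\partial_s$ or $\partial_t$, and correspondingly $W$ for $U$ or $V$. The column $w={}^t(1,m)$ and the row $z=(-m,1)$ satisfy
\begin{equation}\label{rowcol}
Ww-w'=(W_{11}+W_{12}m)w,\qquad z'+zW=(W_{22}-W_{12}m)z .
\end{equation}
By (\ref{G}) and (\ref{rowcol}), the scalar $\Delta=zG\tilde w$ satisfies $\Delta_s=\alpha_1\Delta$ and $\Delta_t=\alpha_2\Delta$ for some $\alpha_1\in L^\infty(0,T;L^2_{\loc})$ and $\alpha_2\in L^\infty(0,T;H^{-1}_{\loc})$. The first equation gives $\|\Delta\|_{H^1(-1,1)}\le C\inf_{(-1,1)}|\Delta|$. The second then gives
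\[
\frac d{dt}\int\phi|\Delta|^2\,ds\le C\int\phi|\Delta|^2\,ds .
\]
Since $\Delta=0$ at $t=0$, it vanishes identically.

Thus $G\tilde w=\mu w$ for a nowhere vanishing $\mu\in\mathcal X$ with $\mu(s,0)=1$. By (\ref{rowcol}),
\[
\mu'=(W_{11}-\tilde W_{11}+W_{12}m-\tilde W_{12}\tilde m)\mu .
\]
For $W=U$, this gives $|\partial_s\log|\mu||\le p$. For $W=V$, the terms in $\lambda^2$ cancel. Integrating by parts and using $|m_s|+|\tilde m_s|\le2(|\lambda|+p)$, we get
\[
\Big|\frac d{dt}\int\phi\log|\mu|\,ds\Big|\le C(1+|\lambda|).
\]
Hence $|\mu(0,t)|\le e^{C(1+|\lambda|)}$, with $C$ independent of $\lambda$.

We now exchange the two components. The ratio $n=w_1/w_2$ obeys $n_s=-\lambda n-\bar q+qn^2$, which we solve to the right from $s=-L$. The same argument gives functions $n$ and $\tilde n$ of modulus at most one, and a function $\nu$ with the same bound as $\mu$, such that
\[
G\begin{pmatrix}1&\tilde n\\\tilde m&1\end{pmatrix}=\begin{pmatrix}1&n\\m&1\end{pmatrix}\begin{pmatrix}\mu&0\\0&\nu\end{pmatrix}.
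\]
For large $\re\lambda$, we have $|\tilde m(0,T)|\le\frac12$, and therefore $|G(0,T,\lambda)|\le Ce^{C|\lambda|}$. By the symmetry $\lambda\mapsto-\bar\lambda$, this bound holds for all large $\lambda\in\Gamma$. So (\ref{type}) holds with $t_1=T$, and Theorem \ref{T1} is proved. \qed

\section{Uniqueness and non-uniqueness for problem (\ref{lie})}

We recall the transformation of \cite{Ha,Ko}. Let $\bm x$ be a smooth solution and $\bm v=\bm x_s$, so that $\bm v_t=\bm v\times\bm v_{ss}$. At $(s,t)=(0,0)$, choose a unit vector $\bm e_1\perp\bm v$ and set $\bm e=\bm e_1+i\,\bm v\times\bm e_1$. Extend $\bm e$ along $s=0$ by $\bm e_t=-(\bm v_t\cdot\bm e)\bm v+\frac i2|\bm v_s|^2\bm e$, and then for each $t$ by $\bm e_s=-(\bm v_s\cdot\bm e)\bm v$. Put $q=\frac12\bm v_s\cdot\bm e$. Then $|\bm x_{ss}|=2|q|$, and
\begin{equation}\label{has}
\begin{aligned}
\bm v_s&=2\re(\bar q\bm e),&\bm e_s&=-2q\bm v,\\
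\bm v_t&=2\re(\overline{iq_s}\,\bm e),\qquad&\bm e_t&=-2iq_s\bm v+i\omega\bm e,
\end{aligned}
\end{equation}
with $\omega$ real. The identity $\bm e_{st}=\bm e_{ts}$ is equivalent to $\omega_s=2(|q|^2)_s$ and $q_t=iq_{ss}+i\omega q$. Since $\omega=2|q|^2$ at $s=0$, this equality holds everywhere, and $q$ solves the focusing equation. Conversely, if $q$ is a smooth solution of the focusing equation, then (\ref{has}) with $\omega=2|q|^2$ is compatible and produces a solution of $\bm v_t=\bm v\times\bm v_{ss}$.

\medskip
\noindent{\it Proof of Theorem \ref{T3}.}
For (i), choose the same $\bm e(0,0)$ for the two filaments. The corresponding functions $q$ have the same initial datum and satisfy (\ref{growth}). On the half line, (\ref{wall}) and (\ref{has}) give $q_s(0,t)=0$, so the even extensions are solutions on the line. By Theorem \ref{T2} (i), the two functions coincide. The linear system (\ref{has}) then determines $\bm v$, and $\bm x_t=\bm v\times\bm v_s$ determines $\bm x$.

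For (ii), take $q$ from Theorem \ref{T2} (ii), solve (\ref{has}) with $\bm v(0,0)=\bm a$, and set
\[
\bm x(s,t)=\int_0^t(\bm v\times\bm v_s)(0,\tau)\,d\tau+\int_0^s\bm v(y,t)\,dy .
\]
This is a smooth solution of (\ref{lie}) on $\R^2$, and it equals $s\bm a$ for $t\le0$. Since $q$ is even, (\ref{wall}) holds, so the restriction to $s\ge0$ solves the problem on the half line. Finally, $|\bm x_{ss}|=2|q|$ gives the growth bound and shows that the filament does not stay straight. \qed

\begin{thebibliography}{99}
\bibitem{A} M. Aiki, Motion of a vortex filament on a slanted plane, arXiv preprint (2017).
\bibitem{AI} M. Aiki and T. Iguchi, Motion of a vortex filament in the half-space, Nonlinear Anal. 75 (2012).
\bibitem{Be} C. Bennewitz, A proof of the local Borg--Marchenko theorem, Comm. Math. Phys. 218 (2001).
\bibitem{Bo} J. Bourgain, Invariant measures for NLS in infinite volume, Comm. Math. Phys. 210 (2000).
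\bibitem{Br} H. Brezis, Semilinear equations in $\R^N$ without condition at infinity, Appl. Math. Optim. 12 (1984).
\bibitem{CKV} A. Chapouto, R. Killip, and M. Visan, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, Duke Math. J. 173 (2024).
\bibitem{CK} A. Cohen and T. Kappeler, Nonuniqueness for solutions of the Korteweg--de Vries equation, Trans. Amer. Math. Soc. 312 (1989).
\bibitem{DSS} B. Dodson, A. Soffer, and T. Spencer, The nonlinear Schr\"odinger equation on $\mathbf Z$ and $\R$ with bounded initial data: examples and conjectures, J. Stat. Phys. 180 (2020).
\bibitem{FKRS} B. Fritzsche, B. Kirstein, I. Ya. Roitberg, and A. L. Sakhnovich, Skew-self-adjoint Dirac systems with a rectangular matrix potential: Weyl theory, direct and inverse problems, arXiv:1112.1325.
\bibitem{GS} I. M. Gelfand and G. E. Shilov, Generalized Functions, Vol. 3, Academic Press, 1967.
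\bibitem{GKO} Z. Guo, S. Kwon, and T. Oh, Poincar\'e--Dulac normal form reduction for unconditional well-posedness of the periodic cubic NLS, Comm. Math. Phys. 322 (2013).
\bibitem{Ha} H. Hasimoto, A soliton on a vortex filament, J. Fluid Mech. 51 (1972).
\bibitem{JS} R. L. Jerrard and D. Smets, On the motion of a curve by its binormal curvature, J. Eur. Math. Soc. 17 (2015).
\bibitem{Ko} N. Koiso, The vortex filament equation and a semilinear Schr\"odinger equation in a Hermitian symmetric space, Osaka J. Math. 34 (1997).
\bibitem{KOY} S. Kwon, T. Oh, and H. Yoon, Normal form approach to unconditional well-posedness of nonlinear dispersive PDEs on the real line, Ann. Fac. Sci. Toulouse Math. 29 (2020).
\bibitem{LRR} C. Laurent, I. Rivas, and L. Rosier, Exact controllability of anisotropic 1D partial differential equations in spaces of analytic functions, arXiv:2502.03800.
\bibitem{MRR} P. Martin, L. Rosier, and P. Rouchon, Controllability of the 1D Schr\"odinger equation using flatness, Automatica 91 (2018).
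\bibitem{Sa1} A. L. Sakhnovich, Skew-self-adjoint discrete and continuous Dirac type systems: inverse problems and Borg--Marchenko theorems, arXiv:math/0511594.
\bibitem{Sa2} A. L. Sakhnovich, Weyl functions and the boundary value problem for a matrix nonlinear Schr\"odinger equation on a semi-strip, arXiv:1403.8111.
\bibitem{Si} B. Simon, A new approach to inverse spectral theory, I. Fundamental formalism, Ann. of Math. 150 (1999).
\bibitem{Ta} S. T\"acklind, Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees partielles du type parabolique, Nova Acta Soc. Sci. Upsaliensis 10 (1936).
\bibitem{Ty} A. Tychonoff, Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur, Mat. Sb. 42 (1935).
\bibitem{ZS} V. E. Zakharov and A. B. Shabat, Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media, Soviet Phys. JETP 34 (1972).
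\end{thebibliography}

\end{document}
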